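\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\title[Allen--Cahn solutions of prescribed topology]{Finite Morse index solutions of the Allen--Cahn equation in $\R^3$ with prescribed genus and number of ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bounded entire solutions of $\Delta u+u-u^3=0$ in $\R^3$ with finite Morse index. At infinity their zero sets are known to behave like embedded minimal surfaces of finite total curvature. We show that they do not obey the topological restrictions of that theory. For every $\gamma\ge0$ and $m\ge4$ we construct a solution of finite Morse index whose zero set is a connected embedded surface of genus $\gamma$ with $m$ ends. Thus the L\'opez--Ros theorem, the Meeks--P\'erez--Ros bounds and the Hoffman--Meeks conjecture all have false analogues for the Allen--Cahn equation. The solutions are built from catenoidal necks and from rings on which two layers interact through Liouville's equation.
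\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Allen--Cahn equation and minimal surfaces}
This paper concerns bounded solutions of
\begin{equation}\label{ac}
S(u):=\Delta u+f(u)=0\quad\text{in }\R^3,\qquad f(u)=u-u^3=-W'(u),
\end{equation}
where $W(u)=\frac14(1-u^2)^2$. We write points as $(x,z)\in\R^2\times\R$ and identify $\R^2$ with $\C$ when convenient. The basic solution is $w(z)=\tanh(z/\sqrt2)$, and we set $E_0=\int_\R w'^2=2\sqrt2/3$. The \emph{Morse index} of $u$ is the supremum of the dimensions of the subspaces of $C_c^\infty(\R^3)$ on which
$$
\mathcal Q(\psi)=\int_{\R^3}|\nabla\psi|^2-f'(u)\psi^2
$$
is negative definite.

Del Pino, Kowalczyk and Wei \cite{DKW} associated a solution of finite Morse index to each nondegenerate, complete, embedded minimal surface of finite total curvature. Its zero set is close to a large dilation of the surface. They proposed to classify the solutions of finite index by analogy with minimal surfaces, and made two conjectures in that direction.

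Both have recently been proved by Liu, Wang, Wei and Wu \cite{LWWW}, using the work of Florit-Simon \cite{FS} and the classification of stable solutions \cite{CFFFS,LLWWWW}. If $u$ has positive finite index, then after a rotation its zero set consists, outside a compact set, of finitely many graphs
\begin{equation}\label{ends}
z=\beta_k\log|x|+b_k+o(1),\qquad \beta_1<\dots<\beta_m .
\end{equation}
If the index is one, then $m=2$ and $u$ is axially symmetric. The next question in the classification is which surfaces can fill in the ends \eqref{ends}.

\subsection{The topology of embedded minimal surfaces}
Let $M\subset\R^3$ be a complete, connected, embedded minimal surface of finite total curvature, with genus $\gamma$ and $m$ ends. The pair $(\gamma,m)$ is severely restricted.
\begin{itemize}
\item If $\gamma=0$, then $M$ is a plane or a catenoid (L\'opez and Ros \cite{LR}).
\item Both $m$ and the index of $M$ are bounded by a function of $\gamma$ (Meeks, P\'erez and Ros \cite{MPR}).
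\item Hoffman and Meeks conjectured that $m\le\gamma+2$; see \cite{MPR}.
\end{itemize}

As far as we know, all previous solutions of finite index with a connected zero set and at least three ends are those of \cite{DKW}, and they inherit these restrictions. The multiple-layer solutions of Agudelo, del Pino and Wei \cite{ADW} have disconnected zero sets, and the solutions of Gui, Liu and Wei \cite{GLW} have two ends. Enciso and Peralta-Salas \cite{EP} prescribed the topology of a compact nodal component in dimensions four and higher, but their solutions have infinite index.

\subsection{Main results}
We prove that none of the three restrictions survives for \eqref{ac}.

\begin{teo}\label{teo1}
Let $\gamma\ge0$ and $m\ge4$ be integers. For every sufficiently large $L$ there is a solution $u_L:\R^3\to(-1,1)$ of \eqref{ac} such that $\nabla u_L\neq0$ on $\{u_L=0\}$, and $\{u_L=0\}$ is a connected, properly embedded surface of genus $\gamma$ with exactly $m$ ends, of the form \eqref{ends}.
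\end{teo}

\begin{teo}\label{teo2}
For every sufficiently large $L$, the Morse index of $u_L$ is finite and is at least $m+\gamma-1$.
\end{teo}

In particular, there are solutions of finite index whose zero set is a sphere with any number $m\ge4$ of punctures, and the genus bounds neither the number of ends nor the index. The types $(\gamma,3)$ with $\gamma\ge1$ are realized in \cite{DKW} through the Costa--Hoffman--Meeks surfaces. Hence \emph{every type $(\gamma,m)$ with $m\ge3$ occurs, except possibly $(0,3)$}. We do not decide this last case.

The mechanism is as follows. Take $m$ nearly horizontal sheets, and join one of them to each of the others by catenoidal necks at mutual distances of order $L$. The forces between the necks can be balanced, but the sheets then cross each other, so that no embedded minimal surface results. Transition layers do not cross. Where two of them would, they come within distance $\sqrt2\log r$ of each other along a circle of large radius $r$, and exchange their asymptotic profiles. We call this a \emph{ring}. A ring creates no topology, but it changes the pair of layers that a given neck joins. If the sizes of the necks increase fast enough, every two consecutive layers end up joined by a neck.

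Several ingredients are borrowed. The necks are the catenoidal solutions of \cite{DKW}; the use of two-end solutions as building blocks is suggested in \cite{GLW}. The interaction of layers is governed by the Toda system, as in \cite{DKPW,ADW,WW}. The balancing equations and their nondegeneracy are modelled on those of Traizet \cite{Tr}. The rings take the place of the chains of handles that Kapouleas \cite{Ka} inserts along the intersection circles of catenoids. The reduction to the heights of the layers, and the use of translations and rotations to remove the last multipliers, follow the pattern of \cite{DKW}.

\section{The building blocks}

Throughout, $\theta:\R\to[0,1]$ is a smooth function equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$, and $e_1,\dots,e_m$ is the standard basis of $\R^m$.

\subsection{Necks}

\begin{prop}\label{neck}
There is $c_0>0$ such that for each $c\ge c_0$ equation \eqref{ac} has a solution $U_c$, radial in $x$ and even in $z$, with the following properties.
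\begin{enumerate}
\item[(a)] $\{U_c=0\}$ is an annulus on which $\nabla U_c\ne0$.
\item[(b)] There is $b(c)\in\R$ such that, with $\ell=c\log|x|+b(c)$, the function
$$D^c=U_c-\big[w(z+\ell)-w(z-\ell)-1\big]$$
and its derivatives of order at most four are bounded for $|x|\ge R_0$ by $C\min\{|x|^{-3/2},e^{-||z|-\ell|/2}\}$. For $|x|\le R_0$, $U_c+1$ and the same derivatives are $O(e^{-|z|/2})$.
\item[(c)] $b(c)$ and $U_c\in C^4_{loc}$ depend continuously on $c$. The constants $C,R_0$ are locally uniform in $c$.
\item[(d)] $U_c$ has Morse index one. Every bounded solution of $\Delta v+f'(U_c)v=0$ is a linear combination of the three partial derivatives of $U_c$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorems 1 and 2 of \cite{DKW} to the catenoid of waist one, with $\alpha=1/c$ and $\beta=0$. This gives (a) and (d). The symmetries are inherited from the catenoid \cite[\S12.1]{DKW}.

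For (b) and (c) we use Lemma 4.1 and Propositions 4.2 and 4.4 of \cite{DKW}, with $p=4$ and $\mu=3$. They give $U_c=\pm w(d-h_1)+O(|x|^{-3})$ in a tube of logarithmic width around the dilated catenoid, where $d$ is the signed distance, and $U_c=\pm1+O(|x|^{-3})$ outside it. The function $h_1$ on the catenoid is bounded, and $|x|^3\Delta h_1\in L^4$. Since $h_1$ is radial on each end, one integration and H\"older's inequality give $h_1'=O(|x|^{-5/2})$. Hence $D^c=O(|x|^{-3/2})$.

The function $D^c$ solves a linear equation with smooth bounded coefficients whose right hand side is $O(|x|^{-2})$, with derivatives. Interior estimates therefore give the same bound for the derivatives of $D^c$. The exponential bounds follow from the maximum principle, since $f'(\pm1)=-2$.

In the results quoted, $h_1$ and the two correctors are unique in closed balls, and all bounds are locally uniform in $\alpha$. Along a sequence $\alpha_k\to\alpha$, any local limit of these functions is thus the corresponding function for $\alpha$. This proves (c).
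\end{proof}

\subsection{Rings}\label{rings}
Layers at heights $q_1<\dots<q_m$ are governed, to leading order, by the Toda system
$$
\Delta q=\TT(q),\qquad \TT_k(q)=12\sqrt2\,\big(e^{-\sqrt2(q_k-q_{k-1})}-e^{-\sqrt2(q_{k+1}-q_k)}\big),
$$
where terms involving $q_0$ or $q_{m+1}$ are omitted.

Consider a profile $\beta\log r+\zeta$, with $\beta,\zeta\in\R^m$, and an index $l$ such that $\beta_{l+1}-\beta_l=\sqrt2(1-a)$ with $a>0$. The \emph{reflection at level $l$} consists in adding
\begin{equation}\label{refl}
\tfrac1{\sqrt2}\log\big(1+(r/R)^{2a}\big)(e_{l+1}-e_l),\qquad 2a\log R=\sqrt2(\zeta_{l+1}-\zeta_l)-\log\tfrac6{a^2}.
\end{equation}
We call $R$ the radius and $a$ the exponent of the ring. The new profile $q$ satisfies
\begin{equation}\label{liou}
\begin{gathered}
48\,e^{-\sqrt2(q_{l+1}-q_l)}=K:=\frac{2a^2}{r^2\cosh^2(a\log(r/R))},\\
\Delta q=\frac{K}{2\sqrt2}(e_{l+1}-e_l).
\end{gathered}
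\end{equation}
For $r\gg R$ it is asymptotic to the \emph{outgoing profile} $\beta'\log r+\zeta'$, which differs from the incoming one only in the entries
\begin{equation}\label{out}
\beta'_{l+1}=\beta_l+\sqrt2,\quad \beta'_l=\beta_{l+1}-\sqrt2,\quad
\zeta'_{l+1}=\zeta_l+\omega,\quad \zeta'_l=\zeta_{l+1}-\omega,
\end{equation}
where $\omega=2^{-1/2}\log(6/a^2)$. Thus, up to constants depending only on $a$, the reflection exchanges the $l$-th and $(l+1)$-th of the lines $t\mapsto(\beta_k-\sqrt2k)t+\zeta_k$, and these two lines cross at $t=\log R$.

\subsection{Balanced configurations}
Fix $\gamma\ge0$ and $m\ge4$. We use $n=m+\gamma-1$ necks. Neck $i$ has a \emph{size} $c_i$, a \emph{position} $P_i\in\C$ and a \emph{level} $j(i)$; it will join the layers $j(i)$ and $j(i)+1$. There is one neck on each level $1,\dots,m-2$, and there are $\gamma+1$ necks on level $m-1$. Neck $1$ is the one on level $1$.

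Near a neck of level $j$ the slopes of the layers are $c_i(e_{j+1}-e_j)$. If $j\ge3$, we reflect successively at the levels $j-1,\dots,2$. By \eqref{out} the outgoing slopes are
$$
Q_1=c_1(e_2-e_1),\qquad Q_i=c_i(e_{j+1}-e_2)+\sqrt2\sum_{l=3}^{j}(e_l-e_2)\quad(j=j(i)\ge2).
$$
Define
$$
\FF_i=\sum_{k\ne i}\frac{\langle Q_i,Q_k\rangle}{P_i-P_k},\qquad \VV=\sum_{i<k}\langle Q_i,Q_k\rangle .
$$
Then
\begin{equation}\label{virial}
\sum_i\FF_i=0,\qquad \sum_iP_i\FF_i=\VV .
\end{equation}

\begin{lemma}\label{conf}
For every $\Lambda_0>0$ there are distinct points $P_i^*$ with $P_1^*=0$, and sizes $c_i^*=\sigma_{j(i)}$ depending only on the level, with the following properties, where $\Sigma=\sum_{i\ge2}c_i^*$.
\begin{enumerate}
\item[(i)] All $\FF_i$ vanish, and the matrix $(\partial\FF_i/\partial P_k)_{i,k\ge3}$ is invertible.
\item[(ii)] The numbers $\sigma_1$, $\sigma_2$, $\Sigma-\sigma_1$, $|\Sigma-2\sigma_1|$ and $\sigma_j-2\sigma_{j-1}$, $3\le j\le m-1$, exceed $\Lambda_0$.
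\item[(iii)] None of $\sigma_2,\dots,\sigma_{m-1}$, $\Sigma-2\sigma_1$ belongs to $\sqrt2\,\mathbb Z$.
\end{enumerate}
\end{lemma}

The proof is given in the appendix. We fix such a configuration, with $\Lambda_0>c_0$ large in terms of $m$ and $\gamma$. We then fix $R_0$ large, and $\delta>0$ with $10\delta<\min_{i\ne k}|P_i^*-P_k^*|$.

\section{Approximation of the solution}

\subsection{The parameters}
Let $T=\log L$, and define $\eta\in\R^m$ by
$$\eta_1=-2\sigma_1,\qquad \eta_2=0,\qquad \eta_{j+1}=2\sigma_j+\sqrt2(j-2)\quad(j\ge2).$$
The necks will have sizes $c_i$ and lie over the points $p_i$, where
$$
c_i=c_i^*+\xi_i/T,\qquad P_i=P_i^*+X_i/T,\qquad p_i=LP_i,\qquad X_1=X_2=0 .
$$
For a neck $i$ of level $j$, let $q^i(r)$ be obtained from the incoming profile
\begin{equation}\label{in}
c_i(e_{j+1}-e_j)\log r+\zeta^i
\end{equation}
by the reflections at the levels $j-1,\dots,2$. Each reflection is computed from the outgoing profile of the previous one, and there are none if $j\le2$. Given $y_i\in\R^m$, \eqref{out} determines a unique $\zeta^i$ for which the final outgoing profile is
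$$T\eta+Q_i\log(r/L)+y_i .$$
To fit the neck $U_{c_i}$ we need $\zeta^i_{j+1}-\zeta^i_j=2b(c_i)$. By \eqref{out} and the choice of $\eta$, this reads
\begin{equation}\label{fit}
y_{1,2}-y_{1,1}=2\xi_1+g_1(c_1),\qquad y_{i,j+1}-y_{i,2}=2\xi_i+g_j(c_i)\quad(i\ge2),
\end{equation}
with continuous functions $g_j$ independent of $L$.

We use \eqref{fit} to define $y_{1,1}$ and the $y_{i,j(i)+1}$, $i\ge2$. We also set $y_{1,2}=0$, and $\xi_i=0$ for one neck on each level $j\ge2$. The remaining entries of $\xi,X,y$ form a vector
$$\mathbf p\in\R^d,\qquad d=(n-1)m+2(n-2)+1 .$$
All estimates below hold for large $L$, uniformly for $\mathbf p$ in a bounded set. Finally we put
$$
\bar y=y_1-\sum_{k\ne1}Q_k\log|P_1-P_k|,\qquad \mu_i=y_i-\bar y-\sum_{k\ne i}Q_k\log|P_i-P_k| ,
$$
so that $\mu_1=0$.

\subsection{The heights of the layers}
From now on
$$r=\min_i|x-p_i|,\qquad \rho=2+r,\qquad \Omega=\{r\ge R_0\},\qquad \theta_i(x)=\theta\big(|x-p_i|/\delta L\big).$$
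Let $Q=\sum_iQ_i$. If $\Sigma>2\sigma_1$, let $B_\infty$ be the term \eqref{refl} for the reflection at level $1$ of the profile $T\eta+\bar y+Q\log(|x|/L)$. Otherwise let $B_\infty=0$. Define
$$
q^0(x)=T\eta+\bar y+\sum_i\big[q^i(|x-p_i|)-T\eta-y_i\big]+\sum_{i\ge2}\mu_i\theta_i(x)+B_\infty(|x|).
$$
We index the rings that occur here by $\nu$, and write $R_\nu$, $a_\nu$, $K_\nu$ for the corresponding objects in \eqref{refl} and \eqref{liou}.

To locate the rings, take $c_i=c_i^*$ and consider the lines
$$\ell_k(t)=\eta_k+Q_{i,k}(t-1)-\sqrt2\,kt,\qquad 0\le t\le1,$$
continued for $t\ge1$ with $Q$ in place of $Q_i$. On $[0,1]$, up to errors bounded in terms of $m$, we have
$$
\begin{array}{lll}
\ell_2=\sigma_j(1-t),&\ell_{j+1}=\sigma_j(1+t)&\text{if } j=j(i)\ge2,\\
\ell_1=-\sigma_1(1+t),&\ell_2=-\sigma_1(1-t)&\text{if } i=1,
\end{array}
$$
and $\ell_k=\eta_k$ for the other $k$. The two lines displayed meet exactly at $t=0$.

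By Lemma \ref{conf}(ii), the only other crossings in $[0,1]$ are those of $\ell_2$ with $\ell_j,\dots,\ell_3$, in this order, at distinct points of $(0,1)$. For $t\ge1$ only $\ell_1$ and $\ell_2$ can cross, and they do so exactly when $\Sigma>2\sigma_1$. These crossings are the reflections that we have performed. Therefore $R_\nu$ is comparable to $L^{t_\nu}$, where $t_\nu$ is the abscissa of the crossing. Moreover, where $r=L^t\ge R_0$ and $p_i$ is the nearest of the points,
\begin{equation}\label{trop}
q^0_k=T\big(\ell_{(k)}(t)+\sqrt2\,kt\big)+O(1+t),
\end{equation}
with $\ell_{(1)}\le\dots\le\ell_{(m)}$ the increasing rearrangement of the lines.

As $L\to\infty$, each $a_\nu$ tends to a number congruent modulo $\mathbb Z$ to $\sigma_j/\sqrt2$ or to $(\Sigma-2\sigma_1)/\sqrt2$. By Lemma \ref{conf}(iii), \emph{the limits of the $a_\nu$ are not integers}.

Fix $\kappa\in(0,\frac12)$ so small that $2\kappa<t_\nu$ for all $\nu$, and that on $[0,2\kappa]$ any two lines, other than the pair meeting at $t=0$, differ by more than $200$. The heights $q$ of our layers are obtained by interpolating, with the cut-off $\theta(r/L^\kappa)$, between \eqref{in} near $p_i$ and $q^0$. Thus $q$ equals \eqref{in} for $r\le2L^\kappa$, and equals $q^0$ for $r\ge3L^\kappa$.

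\begin{lemma}\label{heights}
There are $\vartheta\in(0,\frac15)$ and $A>1$ such that the following holds in $\Omega$.
\begin{enumerate}
\item[(a)] $\rho|\nabla q|+\rho^2|D^2q|\le C$.
\item[(b)] For $r\ge L^\kappa$,
\begin{align*}
48\,e^{-\sqrt2(q_{l+1}-q_l)}&=\sum_{\nu\text{ of level }l}K_\nu+O(\rho^{-2-\vartheta}),\\
\Delta q&=\TT(q)+\sum_i\mu_i\Delta\theta_i+O(\rho^{-2-\vartheta}).
\end{align*}
\item[(c)] $q_{l+1}-q_l\ge100\log\rho$ if $r\le3L^\kappa$, if $r=\delta L$, and if $r\ge L^A$.
\item[(d)] If $r=\delta L$, then $\nabla q=\nabla\sum_kQ_k\log|x-p_k|+O(L^{-1-\vartheta})$.
\end{enumerate}
Moreover $q=\beta\log|x|+\mathrm{const}+o(1)$ and $\nabla q=\beta x/|x|^2+o(1/|x|)$ at infinity, where $\beta_{l+1}-\beta_l\ge100$.
\end{lemma}

\begin{proof}
The term \eqref{refl} differs from zero by $O((r/R)^{2a})$ for $r\le R$, and from its logarithmic asymptote by $O((R/r)^{2a})$ for $r\ge R$. The same holds for its scaled derivatives. By the definition of $\mu_i$, it follows that near $p_i$
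$$q^0=q^i+O(r/L)+O(L^{-\vartheta}),\qquad r\le2\delta L,$$
again with scaled derivatives. In particular the interpolation at $r\sim L^\kappa$ changes $q^0$ by $O(L^{-\vartheta})$. Statements (a), (d) and the behaviour at infinity now follow from the formula for $q^0$ and Lemma \ref{conf}(ii). Statement (c) follows from \eqref{trop} and the choice of $\kappa$, if $A$ is large.

Let $r=L^t$ with $\kappa\le t\le A$. By \eqref{trop}, $\rho^2e^{-\sqrt2(q_{l+1}-q_l)}$ is comparable to $L^{-\sqrt2(\ell_{(l+1)}-\ell_{(l)})(t)}$. This is a negative power of $L$, unless $x$ is near a ring $\nu$ of level $l$ in the sense that $|t-t_\nu|$ is small. The same is true of $\rho^2K_\nu$. Near such a ring, $q$ differs by $O(L^{-\vartheta})$ from the profile in \eqref{liou}. Since $\rho\le3L^A$, we obtain the first identity in (b) after decreasing $\vartheta$. The second follows from it and from \eqref{liou}. For $r\ge L^A$, all terms in (b) are $O(\rho^{-3})$.
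\end{proof}

\subsection{The first approximation and its displacements}
Let $s_k=(-1)^{k-1}$, and write $1=\upsilon_-(z)+\upsilon_+(z)$ with smooth functions $\upsilon_\pm$ vanishing for $\pm z\le-1$. For a neck $i$ of level $j$ let $z_i=\frac12(\zeta^i_j+\zeta^i_{j+1})$. In the region $R_0\le|x-p_i|\le2L^\kappa$ set
$$
D_j=\theta(2r/L^\kappa)\,\upsilon_-D^{c_i},\qquad D_{j+1}=-\theta(2r/L^\kappa)\,\upsilon_+D^{c_i},
$$
where $\upsilon_\pm$ and $D^{c_i}$ are centred at $(p_i,z_i)$. In all other cases let $D_k=0$. In $\Omega\times\R$ we define
$$
V_k=w(z-q_k(x))+D_k,\qquad V=-1+\sum_ks_k(1+V_k).
$$
For $R_0\le|x-p_i|\le L^\kappa$ this equals
\begin{equation}\label{Vneck}
V=-1+s_j\big(1+U_{c_i}(x-p_i,z-z_i)\big)+\sum_{k\ne j,j+1}s_k\big(1+w(z-\zeta^i_k)\big),
\end{equation}
and we use \eqref{Vneck} to define $V$ for $r\le R_0$.

Fix constants
$$
\vartheta_1=\kappa\vartheta/4,\qquad 0<\tau<\vartheta_1/(6A),\qquad \ve=L^{-\vartheta_1}.
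$$
In particular $\tau<\min\{\frac1{20},\frac\vartheta2\}$. We call $h:\R^2\to\R^m$ \emph{admissible} if it vanishes for $r\le2R_0$ and
$$
|h|\le\ve\log\rho,\qquad|\nabla h|\le\ve\rho^{-1},\qquad|\Delta h|\le\ve\rho^{-2-\tau}.
$$
For such $h$ we displace the layers by setting, in $\Omega\times\R$,
$$
V[h]=-1+\sum_ks_k\big(1+V_k(x,z-h_k)\big),\qquad Z_k=-s_k\,\partial_zV_k(x,z-h_k),
$$
and we let $V[h]=V$ elsewhere. By Lemma \ref{heights}(b) and (c), consecutive heights of $q+h$ differ by at least $\sqrt2\log\rho-C$.

The functions $Z_k$ decay like $e^{-|z-q_k-h_k|/2}$. Let $|\cdot|_z$ be the norm of $L^1(dz)\cap L^\infty(dz)$. The derivatives of $D_k$ have norm $O(\rho^{-3/2}\log\rho)$, and the overlap of two layers is $O(\rho^{-2}\log\rho)$. Hence
\begin{equation}\label{Z}
\begin{gathered}
|Z_k+s_kw'(z-q_k-h_k)|_z+|\Delta_xZ_k|_z+|(\partial_z^2+f'(V[h]))Z_k|_z=O(\rho^{-5/4}),\\
|\nabla_xZ_k|_z=O(\rho^{-1}),\qquad \textstyle\int Z_k\nabla Z_l\,dz=O(\rho^{-5/4}),\\
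G_{kl}:=\textstyle\int Z_kZ_l\,dz=E_0\delta_{kl}+O(\rho^{-5/4}).
\end{gathered}
\end{equation}
As $R_0$ is large, the matrix $G$ is uniformly invertible in $\Omega$.

Differentiating, we obtain
\begin{multline}\label{expand}
S(V[h]+\phi)=\Delta\phi+f'(V[h])\phi+\EE(h)-3V[h]\phi^2-\phi^3\\
+\sum_k\big(Z_k\Delta h_k+2\nabla h_k\cdot\nabla_xZ_k+|\nabla h_k|^2\partial_zZ_k\big).
\end{multline}
Here $\EE(h)=S(V)$ for $r\le2R_0$, and in $\Omega\times\R$
$$
\EE(h)=\sum_ks_k(\Delta V_k)(x,z-h_k)+f(V[h]).
$$
The term $\EE(h)$ involves no derivatives of $h$.

\section{The proof of Theorem \ref{teo1}}\label{scheme}

We look for a solution $u=V[h]+\phi$. This section contains the scheme of the proof. Three statements are proved later, in \S\S\ref{lin}--\ref{conc}.

\subsection{Step 1: the linear problem}
Fix an admissible $\bar h$, and let $Z_k$ be the functions associated to it. Let $\chi=1-\theta(r/R_0-1)$, which vanishes for $r\le3R_0$ and equals $1$ for $r\ge4R_0$. We decompose a function $v(x,z)$ as
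\begin{equation}\label{dec}
v=\sum_kh_kZ_k+\phi,\qquad h=\chi\,G^{-1}\Big(\int vZ_l\,dz\Big)_{l}.
\end{equation}
Then $\int\phi Z_k\,dz=0$ for $r\ge4R_0$. Define
$$
\LL_{\bar h}(h,\phi)=\Delta\phi+f'(V[\bar h])\phi+\sum_k\big(Z_k\Delta h_k+2\nabla h_k\cdot\nabla_xZ_k+h_kB_k\big),
$$
where
$$
B_k=\partial_{h_k}\EE(0)\quad\text{if }r\le L^\kappa,\qquad B_k=-\sum_l\partial_k\TT_l(q)\,Z_l\quad\text{if }r>L^\kappa .
$$
If $\bar h=0$ and $r\le L^\kappa$, then $\LL_{\bar h}(h,\phi)=\Delta v+f'(V)v$. We use the norms
\begin{align*}
\|(h,\phi)\|&=\sup\rho^{-\tau}\big(|h|+\rho|\nabla h|\big)+\sup\rho^{4/3}\big(|\phi|+|\nabla\phi|\big),\\
\|\psi\|_*&=\sup\rho^{4/3}|\psi|+\sum_k\sup_{r\ge4R_0}\rho^{2+\tau}\Big|\int\psi Z_k\,dz\Big| .
\end{align*}

Let $\Theta\ge0$ be a nonzero smooth radial function supported in the ball $B_{R_0}\subset\R^3$. Let $Y_i$ be the $\R^2$-valued function $\Theta\nabla_xU_{c_i^*}$, centred at $(p_i,z_i)$. We consider the problem
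\begin{equation}\label{linprob}
\LL_{\bar h}(h,\phi)=\psi+\sum_i\lambda_i\cdot Y_i+\sum_{i\ge2,\,k}\alpha_{ik}\Delta\theta_i\,Z_k
\end{equation}
for $v$, $\lambda_i\in\R^2$ and $\alpha_i\in\R^m$. At each neck $i$, of level $j$, we impose the $m+2$ conditions
\begin{equation}\label{cond}
\begin{aligned}
&\textstyle\int v\,\Theta(x-p_i,z-\zeta^i_k)=0&&(k\ne j,j+1),\\
&\textstyle\int v\,\Upsilon_{i,l}(x-p_i,z-z_i)=0&&(1\le l\le4).
\end{aligned}
\end{equation}
The test functions $\Upsilon_{i,l}$ do not depend on $L$. They are chosen after Lemma \ref{kernel}.

\begin{prop}\label{linear}
If $L$ is large and $\|\psi\|_*<\infty$, then \eqref{linprob}--\eqref{cond} has a unique solution with $\|(h,\phi)\|<\infty$. It satisfies
$$
\|(h,\phi)\|+\sup\rho^{2+\tau}|\Delta h|+|\lambda|+|\alpha|\le CL^{2A\tau}\|\psi\|_* .
$$
\end{prop}

\subsection{Step 2: the remainder}
Taking $\bar h=h$, define $\RR$ by
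\begin{equation}\label{defR}
S(V[h]+\phi)=\LL_h(h,\phi)+\sum_{i,k}\mu_{ik}\Delta\theta_i\,Z_k+\RR(h,\phi).
\end{equation}
By \eqref{expand}, $\RR$ depends pointwise on $h,\nabla h$ and $\phi$ only.

\begin{prop}\label{rem}
If $h$ is admissible and $|\phi|\le\ve\rho^{-4/3}$, then $\|\RR(h,\phi)\|_*\le CT^2L^{A\tau}\ve^2$.
\end{prop}

\subsection{Step 3: the forces on the necks}
For a function $u$ and vectors $\lambda_i$ set
$$\Phi_i=\int(\lambda_i\cdot Y_i)\nabla_xu\ \in\R^2=\C .$$
If $u=V[h]+\phi$ with $\|\phi\|_{C^1}\le\ve$, then $\Phi_i=(\Gamma_i+o(1))\lambda_i$. Here $\Gamma_i=\pm\int\Theta\,\nabla_xU_{c_i^*}\otimes\nabla_xU_{c_i^*}$ is invertible.

\begin{prop}\label{force}
Let $h$ be admissible and $|\phi|+|\nabla\phi|\le\ve\rho^{-4/3}$. Suppose that $u=V[h]+\phi$ solves
\begin{equation}\label{proj}
S(u)=\sum_i\lambda_i\cdot Y_i+\sum_{i\ge2,\,k}(\mu_{ik}+\alpha_{ik})\Delta\theta_i\,Z_k
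\end{equation}
with $|\alpha|\le1$. Then $\overline{\Phi_i}=2\pi E_0L^{-1}\big(\FF_i+O(\ve)\big)$.
\end{prop}

We want the following vector of $\R^d$ to vanish:
$$
\Xi=\Big((\mu_i+\alpha_i)_{i\ge2},\ \ \frac{LT}{2\pi E_0}\big(\overline{\Phi_i}\big)_{i\ge3},\ \ \frac{LT}{2\pi E_0}\operatorname{Re}\big(P_2\overline{\Phi_2}\big)\Big).
$$
The forces $\FF_i$ vanish at the configuration of Lemma \ref{conf}. Hence, in the situation of Proposition \ref{force} and if $\alpha=o(1)$,
\begin{equation}\label{affine}
\Xi=M\mathbf p+\mathbf p_0+o(1).
\end{equation}
The vector $\mathbf p_0$ and the linear map $M$ are independent of $L$, and
$$
M\mathbf p=\big((y_i-y_1)_{i\ge2},\ (\dot\FF_i)_{i\ge3},\ \operatorname{Re}(P_2^*\dot\FF_2)\big).
$$
Here the dot is the differential in the direction $(\xi,X)$, and \eqref{fit} is used without the terms $g_j$.

The map $M$ is invertible. Indeed, suppose $M\mathbf p=0$. Then all $y_i$ are equal, so $\xi_i$ depends only on the level, and $\xi_i=0$ for $i\ge2$. By \eqref{virial},
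$$0=\operatorname{Re}(P_2^*\dot\FF_2)=\dot\VV=\xi_1\sum_{k\ge2}Q_{k,2},$$
and the last sum is negative. Thus $\xi_1=0$. Then $X=0$ by Lemma \ref{conf}(i), and $y=0$ by \eqref{fit}.

\subsection{Step 4: the fixed point}
For $|g|\le\rho^{-2-\tau}$, let
$$\mathcal Gg(x)=\frac1{2\pi}\int\log\frac{|x-x'|}{|x'|}\,g(x')\,dx' .$$
Then $|\nabla\mathcal Gg|\le C/\rho$ and $|\mathcal Gg|\le C(T+\log\rho)$. At infinity, for some constant $\beta'$,
\begin{equation}\label{pot}
\mathcal Gg=\beta'\log|x|+\mathrm{const}+o(1),\qquad\nabla\mathcal Gg=\beta'x/|x|^2+o(1/|x|).
\end{equation}
By Liouville's theorem, $\mathcal Gg$ is the only solution of $\Delta h=g$ with sublinear growth and $h(0)=0$.

Let $\mathcal K$ be the set of triples $(\mathbf p,\omega,\varphi)$ such that
\begin{itemize}
\item $|\mathbf p|\le|M^{-1}|(|\mathbf p_0|+1)$;
\item $\omega$ belongs to the unit ball of $L^\infty(\R^2;\R^m)$, with the weak$*$ topology;
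\item $\varphi:\R^3\to[-1,1]$ is $1$-Lipschitz, with the topology of locally uniform convergence.
\end{itemize}
This set is convex, compact and metrizable. Given such a triple, put
$$
\bar h=\ve T^{-2}\big(1-\theta(r/R_0)\big)\,\mathcal G(\rho^{-2-\tau}\omega),\qquad\bar\phi=\ve T^{-2}\rho^{-4/3}\varphi .
$$
Then $\bar h$ is admissible. Solve \eqref{linprob}--\eqref{cond} with $\psi=-\RR(\bar h,\bar\phi)$, and compute $\Xi$ from the solution, with $u=V+\phi$ on the supports of the $Y_i$. The image of the triple is defined to be
$$
\Big(-M^{-1}\big(\mathbf p_0+\Pi(\Xi-M\mathbf p-\mathbf p_0)\big),\ \ \ve^{-1}T^2\rho^{2+\tau}\Delta h,\ \ \ve^{-1}T^2\rho^{4/3}\phi\Big),
$$
where $\Pi$ is the radial retraction of $\R^d$ onto its closed unit ball.

By Propositions \ref{linear} and \ref{rem}, the solution has size at most $CT^2L^{3A\tau}\ve^2=o(\ve T^{-2})$. So the image lies in $\mathcal K$.

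The map is continuous. Along a convergent sequence of triples, $\bar h$ converges in $C^1_{loc}$. The coefficients and the right hand side of \eqref{linprob} then converge almost everywhere, with locally uniform bounds. The solutions are bounded, and every local limit of them solves the limiting problem, whose solution is unique.

The Schauder--Tychonoff theorem gives a fixed point. There $\bar\phi=\phi$. Also $\bar h=h$, because $h$ has sublinear growth and vanishes for $r\le3R_0$. By \eqref{defR}, $u=V[h]+\phi$ solves \eqref{proj}. Therefore \eqref{affine} holds, $\Pi$ acts as the identity, and the first component of the fixed point equation becomes $\Xi=0$.

We have found $u$ such that
\begin{equation}\label{almost}
S(u)=\lambda_1\cdot Y_1+\lambda_2\cdot Y_2,\qquad p_2\cdot\Phi_2=0 .
\end{equation}
In \S\ref{conc} we show that $\lambda_1=\lambda_2=0$ and describe the zero set of $u$.

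\section{The linearized operator}\label{lin}

We prove Proposition \ref{linear}. We use the fact that every bounded solution of $\Delta v+f'(w(z))v=0$ in $\R^3$ is a multiple of $w'$ \cite[Lemma 5.1]{DKW}.

\subsection{The model problems}
Let $U=U_c$. For $|x|\ge R_0$ split $-\partial_zU=Z_-+Z_+$ into the parts belonging to its two layers:
$$Z_-=-\partial_z\big(w(z+\ell)+\upsilon_-D^c\big),\qquad Z_+=\partial_z\big(w(z-\ell)-\upsilon_+D^c\big).$$

\begin{lemma}\label{kernel}
Consider the solutions of $\Delta v+f'(U)v=\lambda\cdot\Theta\nabla_xU$ that are bounded on vertical cylinders and, for large $|x|$, have the form $v=h_-Z_-+h_+Z_++\phi$ with
$$|h_\pm|=O(|x|^\tau),\qquad\Delta h_\pm=O(|x|^{-11/5}),\qquad|\phi|+|\nabla\phi|=O(|x|^{-4/3}).$$
For all of them $\lambda=0$, and they form a vector space of dimension at most $4$.
\end{lemma}

\begin{proof}
The functions $h_\pm$ have expansions \eqref{pot}, with coefficients $\beta_\pm$. Apply Green's identity on $\{|x|<R\}$ to $v$ and $\nabla_xU$. On $|x|=R$ we have $|\nabla_xU|_z=O(R^{-1})$ and $|D_x^2U|_z=O(R^{-5/4})$. The boundary term is thus $O(R^{-1/4}\log R)$, and so $\lambda=0$.

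Green's identity for $v$ and $\partial_zU$ gives, in the limit, $2\pi E_0(\beta_-+\beta_+)=0$. If $\beta_+=0$, then $v$ is bounded, and Proposition \ref{neck}(d) applies.
\end{proof}

We choose $\Upsilon_{i,1},\dots,\Upsilon_{i,4}\in C_c^\infty(\R^3)$ so that no nonzero element of this space, for $c=c_i^*$, is orthogonal to all four.

The next lemma is a form of the known nondegeneracy of the singular Liouville equation; compare \cite{DEM}.

\begin{lemma}\label{ringker}
Let $K$ be as in \eqref{liou}, with $R=1$ and $a\notin\mathbb Z$. If $\Delta\omega+K\omega=0$ in $\R^2\setminus\{0\}$ and $|\omega|\le C|x|^\tau$, then $\omega=0$.
\end{lemma}

\begin{proof}
In the variable $t=\log|x|$, the Fourier coefficient of order $k$ solves
$$\omega''-k^2\omega+2a^2\cosh^{-2}(at)\,\omega=0.$$
For $k\ge1$ a basis of solutions is $e^{\pm kt}(k\mp a\tanh at)$. As $k\ne a$, the first grows like $e^{kt}$ at $+\infty$ and the second like $e^{-kt}$ at $-\infty$, and each decays at the other end. For $k=0$ a basis is $\tanh at$ and $1-at\tanh at$, and no nonzero combination tends to zero at $-\infty$.
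\end{proof}

\subsection{A priori estimates}
To obtain existence we also treat a periodic version of the problem. Let $R\ge L^{2A}$, and identify opposite sides of the square $[-R,R]^2$. Use the cut-off $\theta(8|x|/R)$ to interpolate between $q+\bar h$ and its value at $(R/4,0)$. This preserves \eqref{Z} and the separation of the layers. Replace $\psi$ by zero for $|x|>R/4$, and add to the right hand side of \eqref{linprob} the term
$$R^{-2}\chi\sum_k\alpha_{0k}Z_k,\qquad\alpha_0\in\R^m .$$
The original problem is the case $R=\infty$, $\alpha_0=0$. We claim that for large $L$, uniformly in $R$,
\begin{equation}\label{apriori}
\NN:=\|(h,\phi)\|+|\lambda|+L^{-\tau}|\alpha|+R^{-\tau}|\alpha_0|\le C\|\psi\|_*
\end{equation}
for every solution with $\NN<\infty$.

We first project the equation. For $r\ge4R_0$, orthogonality and \eqref{Z} give
\begin{align*}
\int\big(\Delta\phi+f'(V[\bar h])\phi\big)Z_k\,dz
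&=\int\phi\,\big(\partial_z^2+f'(V[\bar h])-\Delta_x\big)Z_k-2\nabla_x\phi\cdot\nabla_xZ_k\,dz\\
&=O(\NN\rho^{-7/3}).
\end{align*}
We will see in \eqref{Eneck} that $B_k=O(\rho^{-5})$ for $r\le L^\kappa$. Multiplying \eqref{linprob} by $Z_k$ and inverting $G$, we therefore find, for $r\ge4R_0$,
\begin{equation}\label{heq}
\Delta h-\mathbf 1_{\{r>L^\kappa\}}\TT'(q)h-\sum_i\alpha_i\Delta\theta_i-R^{-2}\alpha_0
=O\big(\|\psi\|_*\rho^{-2-\tau}+\NN\rho^{-11/5}\big).
\end{equation}
In particular $|\Delta h|\le C(\NN+\|\psi\|_*)\rho^{\tau-2}$ there.

Suppose that \eqref{apriori} fails. Then there are sequences with $L\to\infty$, $\NN=1$ and $\|\psi\|_*\to0$. We pass to subsequences freely.

\subsubsection{Near the necks}
We show that $\lambda\to0$, and that $v\to0$ in $C^1$ uniformly on $\{r\le C\}\times\R$ for each $C$. In such a region $\bar h$, $\nabla\bar h$ and $\Delta\bar h$ tend to zero, so that $\LL_{\bar h}(h,\phi)=\Delta v+f'(V)v+o(1)$. We take limits of $v$ centred at points $(p_i,z')$. There are three cases.

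If $z'=z_i$, then by \eqref{heq} the limit is one of the functions of Lemma \ref{kernel}. Hence $\lambda_i\to0$, and the limit vanishes by \eqref{cond}.

If $z'=\zeta^i_k$ with $k\ne j(i),j(i)+1$, the limit solves $\Delta v+f'(w)v=0$. Its projection on $w'$ is harmonic and $O(|x|^\tau)$, hence constant. So the limit is bounded and is a multiple of $w'$. It vanishes by \eqref{cond}.

If the distance from $z'$ to all these heights diverges, the limit is a bounded solution of $\Delta v=2v$, and it vanishes.

\subsubsection{The heights}
Let $\varrho\to\infty$ be any sequence of scales, with $\varrho\le CR$, and consider $\varrho^{-\tau}h(p_i+\varrho x)$. By \eqref{heq} and Lemma \ref{heights}(b), it converges in $C^1_{loc}$ away from finitely many points. The limit $h_\infty$ is bounded by a multiple of the $\tau$-th power of the distance to those points. We check that $h_\infty=0$.

\emph{Case $\varrho$ comparable to $L$.} We may take $\varrho=L$. With $\alpha_k'=\lim L^{-\tau}\alpha_k$ and $\theta_k$ rescaled, the function $h_\infty-\sum_{k\ge2}\alpha_k'\theta_k$ has removable singularities, is harmonic, and has sublinear growth. So it is constant. Since $h_\infty$ vanishes at the $n$ rescaled points $p_k$, we get $\alpha'=0$ and $h_\infty=0$.

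\emph{Case $\varrho$ comparable to $R$.} Then $\Delta h_\infty$ is a constant on a torus, and $h_\infty$ vanishes at one point. Hence $h_\infty=0$ and $R^{-\tau}\alpha_0\to0$.

\emph{Case $\varrho$ comparable to the radius of a ring} that is centred at $p_i$ or is the outer ring. Let $l$ be its level. Then $h_{\infty,l+1}-h_{\infty,l}$ vanishes by Lemma \ref{ringker}. Consequently all components of $h_\infty$ are harmonic in $\R^2\setminus\{0\}$ and are $O(|x|^\tau)$, so they vanish.

\emph{Remaining cases.} All components are harmonic in $\R^2\setminus\{0\}$, and they vanish for the same reason.

Together with the previous step, this shows that
$$\sup\rho^{-\tau}\big(|h|+\rho|\nabla h|\big)+L^{-\tau}|\alpha|+R^{-\tau}|\alpha_0|\to0 .$$

\subsubsection{The orthogonal part}
There remain points $(x',z')$ with $\rho(x')\to\infty$ at which $\rho^{4/3}(|\phi|+|\nabla\phi|)$ stays away from zero. Centre $\rho(x')^{4/3}\phi$ at these points. The terms of \eqref{linprob} that involve $h$, $\alpha$ or $\alpha_0$ are $O(\rho^{\tau-2})=o(\rho^{-4/3})$. We thus obtain a nonzero bounded $C^1_{loc}$ limit. Either it solves $\Delta\phi=2\phi$, or, after a translation, it solves $\Delta\phi+f'(w)\phi=0$ with $\int\phi w'\,dz=0$. Both are impossible, and \eqref{apriori} is proved.

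\subsection{Existence: conclusion of the proof of Proposition \ref{linear}}
In terms of $v$,
$$\LL_{\bar h}(h,\phi)=\Delta v+f'(V[\bar h])v+\sum_kh_k\big(B_k-\Delta Z_k-f'(V[\bar h])Z_k\big).$$
On the torus times $\R$, this is a compact perturbation of the isomorphism
$$\Delta-2:\{v\in L^\infty:\Delta v\in L^\infty\}\to L^\infty,$$
because $f'(V[\bar h])+2$ and the coefficients of the $h_k$ decay as $|z|\to\infty$. There are $2n+(n-1)m+m=n(m+2)$ multipliers, and as many conditions \eqref{cond}. The periodic problem is therefore Fredholm of index zero. By \eqref{apriori} it is uniquely solvable.

Let $R\to\infty$. Since $R^{-2}\alpha_0\to0$, we obtain a solution of \eqref{linprob}--\eqref{cond}, which is unique by \eqref{apriori}.

Finally, $\TT'(q)=O(\rho^{-2})$ everywhere and $\TT'(q)=O(\rho^{-5})$ for $r\ge L^A$. Hence \eqref{heq} gives $\rho^{2+\tau}|\Delta h|\le CL^{2A\tau}\|\psi\|_*$ for $r\ge4R_0$. For $r\le4R_0$ this bound follows from \eqref{dec}, since $v$, $\nabla v$ and $\Delta v$ are bounded there by $C\|\psi\|_*$. \qed

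\section{The size of the remainder: proof of Proposition \ref{rem}}

By \eqref{expand} and \eqref{defR},
$$
\RR=\Big[\EE(h)-\sum_kh_kB_k-\sum_{i,k}\mu_{ik}\Delta\theta_iZ_k\Big]+\sum_k|\nabla h_k|^2\partial_zZ_k-3V[h]\phi^2-\phi^3 .
$$
By \eqref{Z}, the terms outside the bracket have norm $O(\ve^2)$. To estimate the bracket, we write in $\Omega\times\R$
$$
\EE(h)=\sum_ks_kS(V_k)(x,z-h_k)+I,\qquad I=f(V[h])-\sum_ks_kf\big(V_k(x,z-h_k)\big).
$$

\subsection{The region $r\le L^\kappa$}
Each term in \eqref{Vneck} comes from an exact solution, and these solutions are centred at vertical distances at least $100T$ from one another. Hence $S(V)=O(L^{-20})$.

For the flat layers, $S(V_k)=0$. For $z-z_i\ge1$, the function $V_{j+1}$ differs from $-U_{c_i}$ by $O(e^{-\ell})$. For $z-z_i\le1$ it differs from $-1$ by $O(e^{-\ell/2})$. The same holds for its derivatives, and symmetrically for $V_j$. By Lemma \ref{heights}(c), the terms $S(V_k)$ and $I$ are then $O(\rho^{-5})$, and so are their first two derivatives with respect to $h$. Thus
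\begin{equation}\label{Eneck}
|\partial_h\EE|+|\partial_h^2\EE|\le C\rho^{-5}\qquad(|h|\le1).
\end{equation}
The bracket is therefore $O(L^{-20}+\ve^2T^2\rho^{-5})$ in this region.

\subsection{The region $r>L^\kappa$}
Where $D_k=0$ we have
$$S(V_k)=-\Delta q_k\,w'+|\nabla q_k|^2w''.$$
In the annuli where $D_k$ is being cut off, $\Delta q_k=0$ and
$$S(V_k)=\big(1-\theta(2r/L^\kappa)\big)|\nabla q_k|^2w''+O(\rho^{-5/2}).$$
Since $\int w'w''=0$, in both cases the first part of $\EE(h)$ is $O(\rho^{-2})$, and its integral against $Z_k$ equals $E_0\Delta q_k+O(\rho^{-9/4})$.

In those annuli $I=O(\rho^{-5})$. Elsewhere, let $F=q+h$, $d_k=F_{k+1}-F_k$ and $t=z-F_k$. On the interval where $F_k$ is the nearest height, $s_kV[h]=w(t)+e$, with
$$
e=\big(1-w(t+d_{k-1})\big)-\big(1+w(t-d_k)\big)+\cdots .
$$
The omitted terms come from farther layers and are smaller by a factor $O(\rho^{-2})$. As $f'(w)+2=3(1-w^2)$, we get
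$$s_kI=3(1-w^2)e+O(e^2).$$
Since $e^{-\sqrt2d_l}\le C\rho^{-2}$ for all $l$, it follows that $I=O(\rho^{-2})$. Outside this interval $w'(t)=O(\rho^{-1})$. Now $1-w(t)=2e^{-\sqrt2t}+O(e^{-2\sqrt2t})$ for $t>0$, and
$$\int(1-w^2)w'e^{\sqrt2t}\,dt=\int_{-1}^1(1+w)^2\,dw=\frac83 .$$
We conclude that
$$
\int IZ_k\,dz=16\big(e^{-\sqrt2d_k}-e^{-\sqrt2d_{k-1}}\big)+O(\rho^{-3})=-E_0\TT_k(q+h)+O(\rho^{-3}).
$$

So the bracket is $O(\rho^{-2})$, and its integral against $Z_k$ is
$$
E_0\Big[\Delta q-\TT(q)-\sum_i\mu_i\Delta\theta_i\Big]_k-E_0\big[\TT(q+h)-\TT(q)-\TT'(q)h\big]_k+O(\rho^{-9/4}).
$$
The first term is $O(\rho^{-2-\vartheta})$ by Lemma \ref{heights}(b). The second is $O(\ve^2T^2\rho^{-2})$ for $r\le L^A$, and $O(\rho^{-5})$ for $r\ge L^A$. The contribution of this region to $\|\RR\|_*$ is thus at most
$$C\big(L^{-2\kappa/3}+L^{-\kappa\vartheta/2}+\ve^2T^2L^{A\tau}\big).$$
Since $L^{-\kappa\vartheta/2}=\ve^2$, the proof is complete. \qed

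\section{Conclusion of the proof of Theorem \ref{teo1}}\label{conc}

\subsection{Proof of Proposition \ref{force}}
Let $H(x)=C_1\log(L^2+|x|^2)$, with $C_1$ so large that $u$ is close to $\pm1$ for $|z|\ge H$. In that region $u\mp1$ solves a linear equation with zero order coefficient at most $-1$, and right hand side $O(e^{-(|z|-H)/2})$. The function $e^{-(|z|-H)/2}$ is a barrier. So $\phi$ and $\nabla\phi$ are bounded by a multiple of it, and
$$\int(\phi^2+|\nabla\phi|^2)\,dz=O(\rho^{-8/3}\log\rho)\qquad\text{for }r\ge\delta L .$$

Let $e(u)=\frac12|\nabla u|^2+W(u)$ and $F=q+h$. Suppose that $r=\delta L$ or $r\ge L^A$, so that the layers are well separated. Then
\begin{equation}\label{stress}
\begin{aligned}
\int e(u)\,dz&=mE_0+\frac{E_0}2\sum_k|\nabla F_k|^2+O(\rho^{-7/3}),\\
\int\nabla_xu\otimes\nabla_xu\,dz&=E_0\sum_k\nabla F_k\otimes\nabla F_k+O(\rho^{-7/3}).
\end{aligned}
\end{equation}
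Indeed, the term $\int(\partial_zV[h]\,\partial_z\phi+W'(V[h])\phi)\,dz$ is negligible after an integration by parts, because $w''=W'(w)$. The other terms that are linear in $\phi$ contain a factor $\nabla F_k=O(\rho^{-1})$.

We integrate $S(u)\nabla_xu$ over the cylinder $|x-p_i|<\delta L$, in which $S(u)=\lambda_i\cdot Y_i$. With $\mathbf n$ the outer normal, \eqref{stress} gives
\begin{align*}
\Phi_i&=\oint\!\int\big(\partial_{\mathbf n}u\,\nabla_xu-e(u)\mathbf n\big)\,dz\,ds\\
&=E_0\sum_k\oint\Big(\partial_{\mathbf n}F_k\nabla F_k-\tfrac12|\nabla F_k|^2\mathbf n\Big)ds+O(L^{-4/3}).
\end{align*}
By Lemma \ref{heights}(d) we may replace $F$ by $\sum_lQ_l\log|x-p_l|$, with an error $O(\ve/L)$. If $g$ is harmonic in the disc, the last integral for the function $a\log|x-p_i|+g$ equals $2\pi a\nabla g(p_i)$. Hence
$$\Phi_i=2\pi E_0\sum_{l\ne i}\langle Q_i,Q_l\rangle\frac{p_i-p_l}{|p_i-p_l|^2}+O(\ve/L),$$
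which is the assertion. \qed

\subsection{The last multipliers}
Let $u$ satisfy \eqref{almost}. We integrate $S(u)$ against $\nabla_xu$ and against $x^\perp\cdot\nabla_xu$ over $\{|x|<R\}$. By \eqref{pot} and Lemma \ref{heights}, $\nabla F_k=O(1/R)$ and $x^\perp\cdot\nabla F_k=o(1)$ on $|x|=R$. So by \eqref{stress} both boundary terms tend to zero as $R\to\infty$. Since $p_1=0$, we obtain
$$
\Phi_1+\Phi_2=0,\qquad p_2^\perp\cdot\Phi_2=O(|\lambda_1|+|\lambda_2|).
$$
Together with $p_2\cdot\Phi_2=0$ and $|\lambda_i|\le C|\Phi_i|$, this gives $L|\Phi_2|\le C|\Phi_2|$. Therefore $\lambda_1=\lambda_2=0$.

Thus $u_L:=u$ solves \eqref{ac}. It is smooth by elliptic regularity, and $|u_L|<1$ by the maximum principle.

\subsection{The zero set}
Fix $R_1$ large. For $r\ge R_1$ we have $s_k\partial_zu>0$ where $|z-F_k|\le1$, the function $u$ changes sign across each of these layers, and $|u|\ge\frac12$ elsewhere. The zero set over $\{r\ge R_1\}$ therefore consists of $m$ disjoint smooth graphs. By Lemma \ref{heights} and \eqref{pot} they have the form \eqref{ends}, with $\beta_{k+1}-\beta_k\ge99$.

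In the cylinder $|x-p_i|\le2R_1$, the function $u$ is $C^1$-close to \eqref{Vneck}, uniformly in $z$. By Proposition \ref{neck}(a), the zero set over $|x-p_i|\le R_1$ is regular. It consists of an annulus joining the graphs $j(i)$ and $j(i)+1$, and of $m-2$ discs filling in the other graphs.

So $\{u=0\}$ is obtained from $m$ planes by attaching $n$ tubes, with at least one tube between each two consecutive planes. It is connected, has $m$ ends, and has genus $n-(m-1)=\gamma$. \qed

\section{The proof of Theorem \ref{teo2}}

As $L\to\infty$, $u_L$ converges around $(p_i,z_i)$ to $\pm U_{c_i^*}$, which has Morse index one. This gives $n$ test functions with disjoint supports on which $\mathcal Q$ is negative. The index is therefore at least $n=m+\gamma-1$.

Now fix $L$, and write $\mathsf L=\Delta+f'(u)$. It suffices to prove that $\mathcal Q\ge0$ outside a compact set. Indeed, $\mathsf L$ then has a positive solution outside a compact set \cite{FCS}, and this implies finite Morse index by \cite[Theorem 1.2]{De}.

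Let $t_k=z-\beta_k\log|x|$, with $\beta_k$ as in \eqref{ends}. Choose successively $C_0$, $R_2$ and $H_2$ large, and set
$$
E=\{|x|>R_2\}\cup\{|z|>H_2\},\qquad N_k=\{|x|>R_2,\ |t_k|\le C_0\}.
$$
Then $s_k\partial_zu$ lies between two positive constants on $N_k$, and $f'(u)\le-1$ on $E'=E\setminus\bigcup_kN_k$. In $E$ define
$$
\Psi=\sum_ks_k\,\theta\big(2+|t_k|-10\log|x|\big)\,\partial_zu+A_1(R_2^2+|x|^2)^{-3/2},
$$
where the sum is understood to vanish for $|x|\le R_2$.

We have $\mathsf L\,\partial_zu=0$. Where the cut-off functions are not locally constant, the first two derivatives of $u$ are $O(|x|^{-4})$, by exponential decay away from the layers. Hence, if $A_1$ is large, $\mathsf L\Psi\le0$ in $E'$ and $\Psi>0$ on $\partial E'$. By the maximum principle, and after increasing $A_1$, we get $\Psi>0$ in $E$. On $N_k$, the function $\Psi$ lies between two positive constants and $\mathsf L\Psi\le C|x|^{-3}$.

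Let $R_3>R_2$. Let $\psi\in C_c^\infty(E)$ vanish on the bounded sets $N_k\cap\{|x|\le R_3\}$, and put $\xi=\psi/\Psi$. Then, for some $c>0$,
$$
\mathcal Q(\psi)=\int\Psi^2|\nabla\xi|^2-\xi^2\,\Psi\,\mathsf L\Psi\ \ge\ \sum_k\int_{N_k}c\,|\nabla\xi|^2-C|x|^{-3}\xi^2 .
$$
In $N_k$, fix $t_k$ and the polar angle, and regard $\xi$ as a function of $s=|x|$. Since $\xi(R_3)=0$, the Cauchy--Schwarz inequality gives $\xi(s)^2\le\log(s/R_3)\int\xi'^2\,s\,ds$. Therefore
$$\int_{R_3}^\infty s^{-3}\xi^2\,s\,ds\le R_3^{-1}\int_{R_3}^\infty\xi'^2\,s\,ds .$$
So $\mathcal Q(\psi)\ge0$ if $R_3$ is large. \qed

\section{Further comments and open questions}

\subsection{The three-ended sphere}
For $\gamma=0$ and $m=3$ our configuration has two necks, and $\VV=-c_1c_2$ cannot vanish. We do not know whether a solution of finite index can have a thrice-punctured sphere as its zero set. If none does, a trace of the L\'opez--Ros theorem survives for \eqref{ac}.

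\subsection{The value of the Morse index}
We have not computed the index of $u_L$. The formulas in Lemma \ref{ringker} show that the Fourier modes of order less than $a$ are unstable on a ring of exponent $a$. We therefore expect the index to be much larger than $m+\gamma-1$. It would be interesting to know the least index for each topological type.

\subsection{Other potentials}
We have treated only the quartic potential. For a general double well the two phases have different decay rates, and the rule \eqref{out} has to be modified.

\section{Appendix: proof of Lemma \ref{conf}}

We first drop the terms containing $\sqrt2$ from the $Q_i$. With $\hat c_1=-c_1$ and $\hat c_i=c_i$ for $i\ge2$, we then have $\langle Q_i,Q_k\rangle=\hat c_i\hat c_k$ for necks on different levels, and $\langle Q_i,Q_k\rangle=2\hat c_i\hat c_k$ for necks on the same level. Let
$$E(P)=\sum_k\frac{\hat c_k}{P-P_k}.$$
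We construct configurations that satisfy (i), for which the numbers in (ii) are positive, and for which $E$ has a simple zero.

\subsection{The initial configurations}
For $\gamma=0$ and $m=4$, put necks of sizes $\frac34,1,3$ on the levels $1,2,3$, at the points $0,-1,3$. The forces vanish, and $\partial\FF_3/\partial P_3=\frac1{16}$. The numerator of $E$ is $\frac14(13P^2+6P+9)$, which has simple zeros.

For $\gamma\ge1$ we start with $m=3$, from the configuration that gives the Costa--Hoffman--Meeks surfaces in \cite{Tr}. Let $N=\gamma+1$. Put a neck of size $\gamma$ at $0$ on level $1$, and necks of size $1$ at the $N$-th roots of unity on level $2$. The forces vanish. The numerator of $E$ is $P^N+\gamma$, which has simple zeros.

For $1\le k\le N$, the variation $\dot P_i=P_i^k$ ($i\ge2$) produces
$$
\dot\FF_i=P_i^{k-2}\Big(\gamma-2\sum_{\zeta^N=1,\ \zeta\ne1}\frac{1-\zeta^k}{(1-\zeta)^2}\Big)=(k-1)(N+1-k)P_i^{k-2}.
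$$
So the symmetric matrix $(\partial\FF_i/\partial P_l)_{i,l\ge2}$ has a one-dimensional kernel, spanned by the vector $(P_i)_{i\ge2}$. As $P_2\ne0$, deleting its first row and column leaves an invertible matrix.

In all these configurations the numbers in (ii) are positive, except that $\Sigma=2\sigma_1$ when $\gamma=1$.

\subsection{Adding a level}
Let $P_0$ be a simple zero of $E$. Raise all levels $j\ge2$ by one, and insert on level $2$ a new neck, labelled $n+1$, of small size $t>0$ near $P_0$. We solve
$$\VV=0,\qquad\FF_i=0\quad(3\le i\le n),\qquad\FF_{n+1}/t=0$$
for $c_1,P_3,\dots,P_{n+1}$. At $t=0$ the Jacobian is block triangular. Its diagonal blocks are $\partial\VV/\partial c_1=-\Sigma$, the matrix in (i), and $E'(P_0)$. The implicit function theorem thus applies. By \eqref{virial} all forces vanish, and (i) holds for small $t>0$.

Near $P_{n+1}$, the new function $(P-P_{n+1})E(P)$ has the form $t+(P-P_{n+1})^2g_t(P)$, where $g_t$ is holomorphic and close to $E'(P_0)$. So the new $E$ again has simple zeros.

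For small $t$, the numbers in (ii) that were positive remain so, and so does the new one, $\sigma_3-2t$. When $\gamma=1$, the first step gives $c_1=2(1+t)/(2+t)$, and hence
$$\Sigma-2\sigma_1=\frac{t^2}{2+t}\neq0 .$$
By induction we reach every $m\ge4$.

\subsection{Conclusion}
Multiply all sizes by a large number $\Lambda$, and restore the terms containing $\sqrt2$. After division by $\Lambda^2$, the equations $\VV=0$ and $\FF_i=0$ ($i\ge3$) are perturbed by a polynomial in $1/\Lambda$ without constant term. The implicit function theorem gives a solution $c_1/\Lambda,P_3,\dots,P_n$ that is real analytic in $1/\Lambda$ near $0$. It satisfies (i) and (ii) for large $\Lambda$. The numbers in (iii) are nonconstant analytic functions of $\Lambda$, so (iii) holds outside a discrete set of values of $\Lambda$. \qed

\begin{thebibliography}{99}

\bibitem{ADW} O. Agudelo, M. del Pino, J. Wei, \emph{Solutions with multiple catenoidal ends to the Allen--Cahn equation in $\R^3$}, J. Math. Pures Appl. 103 (2015), 142--218.

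\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem{DEM} M. del Pino, P. Esposito, M. Musso, \emph{Nondegeneracy of entire solutions of a singular Liouville equation}, Proc. Amer. Math. Soc. 140 (2012), 581--588.

\bibitem{DKPW} M. del Pino, M. Kowalczyk, F. Pacard, J. Wei, \emph{Multiple-end solutions to the Allen--Cahn equation in $\R^2$}, J. Funct. Anal. 258 (2010), 458--503.

\bibitem{DKW} M. del Pino, M. Kowalczyk, J. Wei, \emph{Entire solutions of the Allen--Cahn equation and complete embedded minimal surfaces of finite total curvature in $\R^3$}, J. Differential Geom. 93 (2013), 67--131. Numbering as in arXiv:0902.2047.

\bibitem{De} B. Devyver, \emph{On the finiteness of the Morse index for Schr\"odinger operators}, Manuscripta Math. 139 (2012), 249--271. Numbering as in arXiv:1011.3390.

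\bibitem{EP} A. Enciso, D. Peralta-Salas, \emph{Bounded solutions to the Allen--Cahn equation with level sets of any compact topology}, Anal. PDE 9 (2016), 1433--1446.

\bibitem{FCS} D. Fischer-Colbrie, R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

\bibitem{FS} E. Florit-Simon, \emph{Phase transitions with bounded index: parallels to De Giorgi's conjecture}, arXiv:2602.03136.

\bibitem{GLW} C. Gui, Y. Liu, J. Wei, \emph{Two-end solutions to the Allen--Cahn equation in $\R^3$}, Adv. Math. 320 (2017), 926--992.

\bibitem{Ka} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. 47 (1997), 95--169.

\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

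\bibitem{LWWW} Y. Liu, K. Wang, J. Wei, K. Wu, \emph{Finite Morse index solutions of the Allen--Cahn equation in $\R^3$}, arXiv:2609.15688.

\bibitem{LR} F. J. L\'opez, A. Ros, \emph{On embedded complete minimal surfaces of genus zero}, J. Differential Geom. 33 (1991), 293--300.

\bibitem{MPR} W. H. Meeks III, J. P\'erez, A. Ros, \emph{Bounds on the topology and index of minimal surfaces}, Acta Math. 223 (2019), 113--149.

\bibitem{Tr} M. Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. 60 (2002), 103--153.

\bibitem{WW} K. Wang, J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019), 1044--1119.

\end{thebibliography}
\end{document}
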